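# Wahl's conjecture in positive characteristic, and a counterexample to the Lakshmibai–Mehta–Parameswaran conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Wahl's conjecture on the surjectivity of Gaussian maps for every full flag variety in every characteristic, and for every $G/P$ in good characteristic. Previous work in characteristic $p$ approached it through the conjecture of Lakshmibai, Mehta and Parameswaran that $G/P\times G/P$ has a Frobenius splitting vanishing to maximal order along the diagonal. We show that this second conjecture is false. It fails for the full flag varieties of types $E_7$ and $E_8$, for every prime $p$.

## 1. Introduction

Let $G$ be a semisimple simply connected group over an algebraically closed field $k$ of characteristic $p\ge 0$. Let $P$ be a reduced parabolic subgroup, let $X=G/P$, and let $\mathcal I$ be the ideal of the diagonal in $X\times X$. For line bundles $\mathcal L,\mathcal M$ on $X$, the isomorphism $\mathcal I/\mathcal I^2\cong\Omega^1_X$ gives the *Gaussian map*
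$$
\Gamma:\ H^0\bigl(X\times X,\ \mathcal I\otimes(\mathcal L\boxtimes\mathcal M)\bigr)\longrightarrow H^0(X,\ \Omega_X^1\otimes\mathcal L\otimes\mathcal M).
$$

**Wahl's conjecture** [W]. *If $\mathcal L$ and $\mathcal M$ are ample, then $\Gamma$ is surjective.*

Kumar [K] proved this in characteristic zero. In characteristic $p>0$, a Frobenius splitting of $X\times X$ is given by a section of $K_{X\times X}^{1-p}$, and this section vanishes along the diagonal to order at most $(p-1)\dim X$. Lakshmibai, Mehta and Parameswaran proposed the following.

**LMP conjecture** ([LMP, §2.4]; see also [BK, §2.C]). *For every $X=G/P$, some Frobenius splitting of $X\times X$ vanishes along the diagonal to order $(p-1)\dim X$.*

The LMP conjecture implies Wahl's conjecture ([LMP] for odd $p$, [LT] in general).

**Previous results.** To my knowledge, all known cases of Wahl's conjecture in characteristic $p$ were obtained by proving the LMP conjecture. They are:

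- Grassmannians [MP], symplectic and orthogonal Grassmannians [LRS], minuscule $G/P$ [BL] and cominuscule $G/P$ [P], in odd characteristic;
- all $G/P$ of type $A$ (Lauritzen–Thomsen [LT]) and of type $C$ (Thomsen [T]);
- type $G_2$ for $p\ge 11$ (Hague [H]).

**New results.** Recall that $p$ is *good* if it divides no nonzero coefficient of a root written in terms of simple roots. All $p\ge7$ are good, and all odd $p$ are good for classical groups.

**Theorem A.** *Let $\mathcal L,\mathcal M$ be ample on $X=G/P$. Assume either that $P$ is a Borel subgroup, or that $p$ is zero or good. Then $\Gamma$ is surjective. Moreover, its kernel and its target have good filtrations as $G$-modules.*

**Theorem B.** *Let $G$ be of type $E_7$ or $E_8$, let $X=G/B$, and let $p$ be any prime. No Frobenius splitting of $X\times X$ vanishes along the diagonal to order $(p-1)\dim X$. In particular, the LMP conjecture is false.*

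For these two varieties, Wahl's conjecture therefore holds in every characteristic, although the splitting intended to prove it never exists. I do not settle Wahl's conjecture for general $P\ne B$ at bad primes, or the remaining cases of the LMP conjecture.

**Methods.** Both proofs follow the viewpoint of Kumar and Littelmann [KL], who study splittings of flag varieties through divided powers of root vectors.

Theorem A uses Mathieu's theorem on good filtrations, a consequence of the canonical splitting, to reduce to highest weight vectors. As in [K], one such vector is needed for each suitable positive root. We write them down explicitly.

For Theorem B, we turn a hypothetical splitting into a vector in a $G$-module that is not killed by the product of the $(p-1)$-st divided powers of all positive root vectors. This product is the counterpart of the element $F_o$ of [KL], and a related reformulation appears in [H]. We then test the vector on a family of $G$-bundles on $\mathbb P^1$. The result is a nonzero section of a line bundle on $(\mathbb P^1)^4$ with more zeros than its degree allows.

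## 2. Notation and standard facts

Fix opposite Borel subgroups $B=TU$ and $B^-$. Write $R^+$ for the positive roots, $\alpha_i$ for the simple roots in Bourbaki's numbering, $\varpi_i$ for the fundamental weights, and $\rho=\sum\varpi_i$. Put $\lambda_i=\langle\lambda,\alpha_i^\vee\rangle$.

Fix a Chevalley basis with root vectors $e_\alpha$. The root subgroups act on rational modules by $x_\alpha(t)=\sum_n t^nE_\alpha^{(n)}$, and we abbreviate $x_i=x_{\alpha_i}$. For a vector $v$, let $\deg_\alpha v$ be the degree of the polynomial $t\mapsto x_\alpha(t)v$.

For dominant $\lambda$, let $\nabla(\lambda)=H^0(G/B^-,\mathcal L(\lambda))$, and let $\Delta(\lambda)$ be the Weyl module. A *good filtration* is a filtration with factors of the form $\nabla(\lambda)$. We use three standard facts.

**(F1)** The module $\nabla(\lambda)\otimes\nabla(\mu)$ has a good filtration [M].

**(F2)** A finite-dimensional module $N$ has a good filtration if and only if $\operatorname{Ext}^1_G(\Delta(\eta),N)=0$ for all dominant $\eta$. In that case, if $\eta$ is a maximal weight of $N$, the factors $\nabla(\eta)$ can be placed at the top of the filtration, where they form a direct sum [J, II.4.16].

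**(F3)** If $f\cdot(dx_1\wedge\dots\wedge dx_n)^{1-p}$ defines a Frobenius splitting of $\mathbb A^n$, then $(x_1\cdots x_n)^{p-1}$ occurs in $f$ with nonzero coefficient ([MR]; [BK, §1.3]).

## 3. Proof of Theorem A

### 3.1. Reduction to $U$-invariants

The following lemma is in the spirit of Donkin's work [D].

**Lemma 1.** *Let $f:M\to N$ be a map of finite-dimensional $G$-modules. Suppose that $M$ has a good filtration and that $f(M^U)=N^U$. Then $f$ is surjective, and $N$ and $\ker f$ have good filtrations.*

*Proof.* Let $\eta$ be a maximal weight of $M\oplus N$. The projections to the $\eta$-weight spaces are $B^-$-equivariant. By Frobenius reciprocity they give $G$-maps
$$
c_M:M\to\nabla(\eta)\otimes M_\eta,\qquad c_N:N\to\nabla(\eta)\otimes N_\eta,
$$
compatible with $f$. By (F2), $c_M$ is onto and its kernel $M'$ has a good filtration. Since $N_\eta\subset N^U$, the map $M_\eta\to N_\eta$ is onto. Hence $c_Nf$ is onto.

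Put $N'=\ker c_N$. The only weight of $\nabla(\eta)^U$ is $\eta$, so $(M')^U=\bigoplus_{\nu\ne\eta}M^U_\nu$, and likewise for $N'$. Thus $M'\to N'$ satisfies the hypotheses. By induction on dimension, $f$ is onto and $N$ has a good filtration.

Finally, $\operatorname{Hom}_G(\Delta(\nu),M)=M^U_\nu$, and likewise for $N$. The long exact sequence gives $\operatorname{Ext}^1_G(\Delta(\nu),\ker f)=0$, and (F2) applies. ∎

Take $P\supset B^-$, and let $I$ index the simple roots of its Levi factor. Write $\mathcal L=\mathcal L(\lambda)$ and $\mathcal M=\mathcal L(\mu)$. Ampleness means
$$
\lambda_i=\mu_i=0\quad(i\in I),\qquad \lambda_i,\mu_i\ge1\quad(i\notin I).
$$
The source of $\Gamma$ is the kernel of the multiplication $\nabla(\lambda)\otimes\nabla(\mu)\to\nabla(\lambda+\mu)$. It has a good filtration by (F1) and (F2). It therefore suffices to prove that $\Gamma$ is surjective on $U$-invariants.

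### 3.2. The invariants

Identify $U$ with the open cell of $G/B^-$. The highest weight vector $s_\lambda\in\nabla(\lambda)$ trivializes $\mathcal L(\lambda)$ on this cell.

Write $U=U^i\rtimes x_i(k)$. The map $(u',t)\mapsto u'x_i(t)B^-$ extends to an open immersion $U^i\times\mathbb P^1\to G/B^-$, and $s_\lambda$ vanishes to order $\lambda_i$ along $t=\infty$. These charts cover $G/B^-$ outside codimension two.

For $F\in k[U]$, define
$$
l_i(F)=\deg_tF(x_i(t)u),\qquad r_i(F)=\deg_tF(ux_i(t)),
$$
with $u$ generic. Then $Fs_\lambda$ is a global section if and only if $r_i(F)\le\lambda_i$ for all $i$.

For $\beta\in R^+$, let $\omega_\beta=e_\beta^*(u^{-1}du)$ be the corresponding left-invariant one-form on $U$. Put
$$
q_i(\beta)=\max\{n\ge0:\ \beta-n\alpha_i\in R^+\cup\{0\}\}.
$$
On the chart above,
$$
u^{-1}du=\operatorname{Ad}(x_i(-t))(u'^{-1}du')+e_{\alpha_i}\,dt.
$$
If $\beta\neq\alpha_i$ and $q=q_i(\beta)$, then $E_{\alpha_i}^{(q)}e_{\beta-q\alpha_i}=\pm e_\beta$. So $\omega_\beta$ has a pole of order exactly $q$ along $t=\infty$. For $\beta=\alpha_i$ the order is $2$.

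A $U$-invariant weight vector in the target of $\Gamma$ pulls back to a multiple of some $\omega_\beta s_{\lambda+\mu}$ on $G/B^-$. This pullback is injective, and regularity forces
$$
q_i(\beta)\le\lambda_i+\mu_i\quad\text{for all }i.\tag{1}
$$
In particular, $q_i(\beta)>0$ implies $i\notin I$.

**Proposition 2.** *Under the hypotheses of Theorem A, suppose that $\beta$ satisfies (1). Then there is $F\in k[U]$ such that $F(1)=0$, the differential $dF_1$ is a nonzero multiple of $e_\beta^*$, and*
$$
l_i(F)\le\lambda_i,\qquad r_i(F)\le\mu_i\qquad\text{for all }i.
$$

This implies Theorem A. Indeed, $F(x^{-1}y)\,s_\lambda(x)s_\mu(y)$ is then a $U$-invariant element of $\nabla(\lambda)\otimes\nabla(\mu)$. It vanishes on the diagonal, and its image under $\Gamma$ is a nonzero multiple of $\omega_\beta s_{\lambda+\mu}$.

### 3.3. Proof of Proposition 2

Each $F$ below has the same $T$-weight as $e_\beta^*$. So $F(1)=0$ and $dF_1\in ke_\beta^*$ automatically.

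**Case 1: $q_i(\beta)\le1$ for all $i$.** This covers all simply laced types. Write $\beta=\sum c_i\alpha_i$ and choose $j\notin I$ with $c_j\ne0$ in $k$. If $p$ is zero or good, any $j$ with $q_j(\beta)=1$ will do. If $P$ is a Borel subgroup, such a $j$ exists because the $c_i$ have greatest common divisor $1$.

In the Lie algebra of the maximal torus of the adjoint group, choose $h$ with $\alpha_i(h)=\delta_{ij}$. Set
$$
F(u)=e_\beta^*(\operatorname{Ad}(u)h-h).
$$
Then $l_i(F)\le q_i(\beta)\le\lambda_i$ and $r_i(F)\le\delta_{ij}\le\mu_i$. Also $dF_1=-c_je_\beta^*\ne0$.

The roots with some $q_i(\beta)\ge2$ are as follows. Strings of digits give coefficients of simple roots.

| Type | $\beta$ | $i$ |
|---|---|---|
| $B_n$ | $\epsilon_a+\epsilon_n$, $a<n$ | $n$ |
| $C_n$ | $2\epsilon_a$, $a<n$ | $a$ |
| $F_4$ | $0120,\ 1120,\ 1242$ | $3$ |
| $F_4$ | $0122,\ 1122,\ 1222$ | $4$ |
| $G_2$ | $2\alpha_1+\alpha_2,\ 3\alpha_1+\alpha_2$ | $1$ |

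For extremal weight vectors $v_\eta,v_{\eta'}$ of a Weyl module, let $[\eta'|\eta](u)$ be the coefficient of $v_{\eta'}$ in $uv_\eta$. Extremal weights are ends of root strings, so
$$
l_j([\eta'|\eta])\le\max(0,\eta'_j),\qquad r_j([\eta'|\eta])\le\max(0,-\eta_j).\tag{2}
$$
If $\langle\eta,\beta^\vee\rangle=-1$, then $e_\beta v_\eta\ne0$. In that case $[\eta+\beta|\eta]$ has nonzero differential at $1$.

**Case 2: the listed roots in types $B$, $C$, $F_4$, other than $1242$.** Here $\beta$ is long, $\alpha_i$ is short and $c_i=2$, so $\langle\varpi_i,\beta^\vee\rangle=1$. Also $\langle\beta,\alpha_i^\vee\rangle=2$, and $\langle\beta,\alpha_j^\vee\rangle\le1$ for $j\ne i$.

Take $F=[\varpi_i|\varpi_i-\beta]$. By (2), all $l_j(F)$ and $r_j(F)$ are at most $1$. They vanish unless $\langle\beta,\alpha_j^\vee\rangle>0$. In that event $q_j(\beta)>0$, so $j\notin I$.

**Case 3: $\beta=1242$ in $F_4$.** We have $3\notin I$. Write $\beta=\eta+\eta'$ with the short roots
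$$
\eta=0121=\varpi_3-\varpi_1,\qquad \eta'=\eta+\alpha_1=\varpi_1-\varpi_2+\varpi_3.
$$
Work in the $26$-dimensional Weyl module, normalized so that $v_{\eta'}=e_{\alpha_1}v_\eta$ and $v_{-\eta}=e_{\alpha_1}v_{-\eta'}$. If $1\notin I$, then $F=[\eta'|-\eta]$ works by (2).

If $1\in I$, then $p\neq2$ by hypothesis. Let $\chi:U\to\mathbb G_a$ be the $\alpha_1$-coordinate. Put $D=[\eta|-\eta]$ and
$$
F=[\eta'|-\eta]+[\eta|-\eta']-\chi D.
$$
Left translation by $x_1(t)$ adds $tD$ to the first term and fixes the second. Right translation fixes the first and adds $tD$ to the second. Both add $tD$ to $\chi D$. Hence $l_1(F)=r_1(F)=0$. By (2), $l_j(F)$ and $r_j(F)$ are at most $\delta_{j3}$ for the other $j$.

Since $e_\beta$ commutes with $e_{\alpha_1}$, the first two terms have the same nonzero differential at $1$. The third has differential zero. As $p\neq2$, we get $dF_1\ne0$.

**Case 4: $\beta=q\alpha_1+\alpha_2$ in $G_2$, with $q=2,3$.** By (1), we can write $q=a+b$ with $1\le a\le\lambda_1$ and $1\le b\le\mu_1$.

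The weight $\beta$ part of the distribution algebra of $U$ has dimension $q+1$. It is spanned by the elements $E_{\alpha_1}^{(n)}E_{\alpha_2}E_{\alpha_1}^{(q-n)}$, $0\le n\le q$, which therefore form a basis. Let $F\in k[U]$ be the member of the dual basis indexed by $n=a$.

Then $l_1(F)\le a$, $r_1(F)\le b$ and $l_2(F)=r_2(F)=0$. Up to sign, $e_\beta$ is the alternating sum of these basis elements, so $dF_1=\pm e_\beta^*$.

This proves Proposition 2 and Theorem A. ∎

**Remark.** The hypothesis on $p$ was used only to choose $j$ in Case 1, and in Case 3. A suitable $j$ exists in every characteristic for types $A$ and $C$ and for cominuscule $G/P$. So the proof also covers all the previously known cases listed in §1.

## 4. From a splitting to a vector

The rest of the paper proves Theorem B. Put $m=p-1$.

### 4.1. The root system $E_7$

Let $\mathcal S$ be the set of the seven nonempty subsets of $\{1,2,3\}$. We label Kostant's cascade of mutually orthogonal roots of $E_7$ by $\mathcal S$:
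$$
\begin{gathered}
\beta_1=2234321,\qquad \beta_{13}=0112221,\qquad \beta_{123}=0112100,\\
\beta_2=\alpha_2,\qquad\beta_{12}=\alpha_3,\qquad\beta_{23}=\alpha_5,\qquad\beta_3=\alpha_7.
\end{gathered}
$$
Then
$$
\begin{aligned}
2\alpha_1&=\beta_1-\beta_{12}-\beta_{13}-\beta_{123},\\
2\alpha_4&=\beta_{123}-\beta_2-\beta_{12}-\beta_{23},\\
2\alpha_6&=\beta_{13}-\beta_3-\beta_{23}-\beta_{123}.
\end{aligned}\tag{3}
$$
Thus
$$
\gamma_i=\tfrac12\sum_{A\ni i}\beta_A\qquad(i=1,2,3)
$$
are roots. They are obtained from $\alpha_1,\alpha_4,\alpha_6$ by reflections in the $\beta_A$. Taking differences and further reflections gives all $126$ roots:
$$
\pm\beta_A\quad(A\in\mathcal S),\qquad \tfrac12\sum_{|A\cap C|\text{ odd}}\pm\beta_A\quad(C\in\mathcal S).\tag{4}
$$
Write $E_A^{(n)}=E_{\beta_A}^{(n)}$ and $F_A^{(n)}=E_{-\beta_A}^{(n)}$.

### 4.2. The vector

**Proposition 3.** *Suppose that Theorem B fails in characteristic $p$. Then some rational module for the simply connected group of type $E_7$ contains a vector $s$ of weight zero with the following properties.*

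- **(S1)** $\deg_\alpha s\le2m$ *for every simple root $\alpha$.*
- **(S2)** $\prod_AE_A^{(n_A)}s=0$ *whenever* $\sum_A n_A>7m$.
- **(S3)** *The module generated by* $w=\prod_AE_A^{(m)}s$ *has $2m\rho$ as a weight.*

*Proof.* Let $G$ have type $E_r$, with $r=7$ or $8$, and put $N=\dim G/B$. Let $\mathcal K$ consist of the $\beta_A$, together with the highest root $\theta_8$ if $r=8$. These are $r$ orthogonal roots, so the product of their reflections is $w_0=-1$. Their heights add up to $35$ or $64$, while $N=63$ or $120$. In both cases
$$
2\sum_{\beta\in\mathcal K}\operatorname{ht}\beta-N=r.\tag{5}
$$

Let $\sigma$ be a splitting that vanishes to order $mN$ along the diagonal. Identify $X\times X$ with $G/B\times G/B^-$, whose open orbit is $G/T$. On this orbit, $K^{1-p}$ has a nowhere vanishing $G$-invariant section. Dividing $\sigma$ by it gives $s\in k[G]^T$. We let $G$ act on $k[G]$ by right translation.

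For $g\in G$ and $\beta\in R^+$, the map $t\mapsto(gB,\,gx_\beta(t)B^-)$ extends to $\mathbb P^1$. The pullback of $K^{1-p}$ has degree $2m\operatorname{ht}\beta$. Hence $\deg_\beta s\le2m\operatorname{ht}\beta$, which gives (S1).

Similarly, the map
$$
(t_\beta)\longmapsto\Bigl(gB,\ g\prod_{\beta\in\mathcal K}x_\beta(t_\beta)B^-\Bigr)
$$
extends to $(\mathbb P^1)^r$ and sends $(\infty,\dots,\infty)$ to the diagonal. As a section of the pulled-back bundle, the monomial $\prod t_\beta^{n_\beta}$ vanishes at that point to order $\sum(2m\operatorname{ht}\beta-n_\beta)$. By (5),
$$
\prod_{\beta\in\mathcal K}E_\beta^{(n_\beta)}s=0\qquad\text{if }\ \sum n_\beta>rm.
$$

Now apply (F3) to the open set $U^-\times U\subset G/T$. Parametrize $U$ as a product of root subgroups in any order. We obtain
$$
\prod_{\beta\in R^+}E_\beta^{(m)}s\ne0
$$
for that order. For $r=7$, put the roots of $\mathcal K$ on the right. This gives (S3).

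For $r=8$, replace $s$ by $E_{\theta_8}^{(m)}s$, and note that $E_{\theta_8}^{(m)}$ commutes with the subgroup $E_7$. Properties (S1) and (S2) follow at once. For (S3), order the roots from the right as follows: $\theta_8$, the $\beta_A$, the other positive roots of $E_7$, and the rest. ∎

From now on $G$ has type $E_7$, and $s,w$ are as in Proposition 3. We will derive a contradiction.

### 4.3. A degree bound

Let $H=\prod_{A\in\mathcal S}SL_2$, mapping to $G$ through the roots $\beta_A$. By (S2), $w$ is a highest weight vector for $H$, of weight $\kappa=m\sum_A\beta_A$. The $H$-module $W$ generated by $w$ is spanned by the vectors
$$
F^{(b)}w=\prod_AF_A^{(b_A)}w,\qquad 0\le b_A\le2m,
$$
which have distinct weights.

**Lemma 4.** *For $i=1,2,3$,*
$$
\deg_{\gamma_i}F^{(b)}w\le2m+\sum_{A\ni i}\min(b_A,m).
$$

*Proof.* For $J\subset\mathcal S$, let $n_J\in H$ have component $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ for $A\in J$ and component $1$ otherwise. We first show that
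$$
\prod_AE_A^{(m)}\,n_Js=\pm w.\tag{6}
$$

The $H$-span of $s$ is spanned by vectors $\prod F_A^{(b_A)}\prod E_A^{(n_A)}s$ with $\sum n_A\le7m$. So $\kappa$ is a maximal weight of this span, with weight space $kw$.

Let $h\in H$, and let $(a_A,a_A')$ be the first row of its $A$-component. By the Gauss decomposition and density, the weight $\kappa$ component of $hs$ is
$$
\prod_A a_A^{2m}(a'_A/a_A)^m\,w=\prod_A(a_Aa_A')^m\,w.
$$
Take $h=\prod_A x_{\beta_A}(t_A)\,n_J$ and compare coefficients of $\prod t_A^m$. Since $n_Js$ has weight zero, this gives (6).

Next, $x_{\gamma_i}$ commutes with every $E_A^{(n)}$, and with $F_A^{(n)}$ when $i\notin A$. When $i\in A$, we have
$$
x_{\gamma_i}(t)x_{-\beta_A}(y)=x_{-\beta_A}(y)\,x_{\gamma_i-\beta_A}(\pm ty)\,x_{\gamma_i}(t).
$$
So in this case $F_A^{(n)}$ increases $\deg_{\gamma_i}$ by at most $n$.

Put $J=\{A\ni i:\ b_A>m\}$. By (3), we can choose $J'$ so that $n_Jn_{J'}$ takes a simple root to $\gamma_i$. Then $\deg_{\gamma_i}(n_Jn_{J'}s)\le2m$ by (S1). By (6),
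$$
n_Jw=\pm\prod_{A\in J}F_A^{(m)}\prod_{A\notin J}E_A^{(m)}\,n_Jn_{J'}s.
$$
Hence $\deg_{\gamma_i}(n_Jw)\le2m+m|J|$.

Finally, the weight space of $W$ containing $F^{(b)}w$ is spanned by
$$
\prod_{A\in J}E_A^{(2m-b_A)}\prod_{A\notin J}F_A^{(b_A)}\,n_Jw.
$$
The stated bound follows. ∎

For $x=(x_A)\in(k^2)^{\mathcal S}$, put
$$
w(x)=\sum_b\Bigl(\prod_Ax_{A,1}^{2m-b_A}x_{A,2}^{b_A}\Bigr)F^{(b)}w.
$$
If $x$ is the tuple of first columns of $h\in H$, then $w(x)=hw$. Thus $w(hx)=hw(x)$, and the vectors $w(x)$ span $W$. Lemma 4 gives, for an indeterminate $a$,
$$
t^{6m}\,x_{\gamma_i}(a/t)\,w(x)\quad\text{has all coordinates in the ideal}\quad\prod_{A\ni i}(t,\ x_{A,2})^m\subset k[a,t,x].\tag{7}
$$
Indeed, the term indexed by $b$ is divisible by $\prod_{A\ni i}t^{\,m-\min(b_A,m)}x_{A,2}^{b_A}$.

## 5. A vanishing lemma

**Lemma 5.** *For each $A\in\{12,13,23\}$, let $\Sigma_A\subset k$ have four elements, and let $p_{c,A}\in\mathbb P^1$, $c\in\Sigma_A$, be distinct points. Assume, for each $A$, that no automorphism of $\mathbb P^1$ sends every $p_{c,A}$ to $c$.*

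*Let $\Psi$ be a section of $\mathcal O(2m,2m,2m,2m)$ on $(\mathbb P^1)^4$, with coordinates $z,x_{12},x_{13},x_{23}$. Suppose that, near each fibre $z=c$, it lies in the ideal*
$$
\prod_{A:\ c\in\Sigma_A}(z-c,\ \ell_{c,A})^m,
$$
*where $\ell_{c,A}$ is a linear form in $x_A$ vanishing at $p_{c,A}$. Then $\Psi=0$.*

*Proof.* Fix $A$. Consider the curves in $\mathbb P^1\times\mathbb P^1$ that pass through the four points $(c,p_{c,A})$ and are defined by forms of degree $1$ in $z$ and $2$ in $x_A$. They form at least a pencil.

Each member is either a graph $z=\varphi(x_A)$ with $\deg\varphi=2$, or the union of a line $x_A=\text{const}$ and a $(1,1)$-curve. Such a line contains at most one of the four points. A $(1,1)$-curve contains at most three of them, and is determined by three. So only finitely many members are not graphs, and a graph passes through the general point.

Hence a general point of $(\mathbb P^1)^4$ lies on a curve
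$$
z=\varphi_{12}(x_{12})=\varphi_{13}(x_{13})=\varphi_{23}(x_{23}),
$$
with $\deg\varphi_A=2$ and $\varphi_A(p_{c,A})=c$. Let $C$ be the normalization of a component through that point. The three maps $x_A:C\to\mathbb P^1$ have a common degree $e>0$, and $z$ has degree $2e$. So the line bundle has degree $10me$ on $C$.

At a point of $C$ with $x_A=p_{c,A}$, the function $z-c$ is divisible by $\ell_{c,A}$. Therefore $\Psi|_C$ vanishes on the divisor
$$
m\sum_A\sum_{c\in\Sigma_A}x_A^*(p_{c,A}),
$$
which has degree $12me$. Hence $\Psi|_C=0$, and so $\Psi=0$. ∎

## 6. Six Hecke modifications

We now modify the trivial $G$-bundle on $\mathbb P^1$ at six points so that it acquires splitting type $\gamma_3^\vee$. We also show that these modifications move in a sufficiently large family. Everything is written in terms of matrices.

### 6.1. Gradings and a local slice

Put $\gamma=\gamma_3$. Define the *degree* of a weight $\nu$ to be $\langle\nu,\gamma^\vee\rangle$, and its *colour* to be
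$$
(\langle\nu,\beta_1^\vee\rangle,\ \langle\nu,\beta_2^\vee\rangle)\bmod2.
$$
We write $Z(d)$ for the degree $d$ component of $Z$, and use superscripts for colours. Both $H$ and the subgroup $SL_2$ attached to $\gamma$ preserve colours. Explicit $2\times2$ matrices in this section belong to the latter subgroup.

The Lie algebra $\mathfrak g$ has degrees $-2,\dots,2$, and $\mathfrak g(2)=ke_\gamma$. Let $Q$ be the parabolic subgroup with Lie algebra $\mathfrak q=\bigoplus_{d\le0}\mathfrak g(d)$. Put
$$
Y=\mathfrak g^{10}(1)\oplus\mathfrak g^{01}(1)\oplus\mathfrak g^{11}(1).
$$
For $y=\sum y_\nu e_\nu\in Y$, put $\iota(y)=\prod x_\nu(y_\nu)$, in a fixed order. Finally, put
$$
g_*=\begin{pmatrix}1&-1\\1&0\end{pmatrix}=x_{-\gamma}(1)\,x_\gamma(-1).
$$

**Lemma 6.** *The map*
$$
\Theta:Q\times Y\times H\to G,\qquad(q,y,h)\mapsto q\,\iota(y)\,g_*h,
$$
*is smooth at $(1,0,1)$. In particular, it is dominant.*

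*Proof.* We must show that $\operatorname{Ad}(g_*)\operatorname{Lie}H$ maps onto $\mathfrak g^{00}/\mathfrak q^{00}$. Since $x_{-\gamma}(1)\in Q$, we may replace $g_*$ by $x_\gamma(-1)$.

By (4), this quotient has a basis consisting of $e_\gamma$ and the vectors $e_{\beta_A},e_{\gamma-\beta_A}$ with $3\in A$. Up to sign, these are the images of $[e_{\beta_3},e_{-\beta_3}]$, of $e_{\beta_A}$, and of $e_{-\beta_A}$, respectively. ∎

### 6.2. The modifications

A *configuration* consists of four distinct points $a_1,a_2,b_1,b_2\in k\setminus\{0,1\}$ and an element $h_c\in H$ for each of these points $c$. Configurations form an irreducible variety.

Let $\Sigma=\{a_1,a_2,b_1,b_2,0,1\}$. Give the $a_j$ type $1$, the $b_l$ type $2$, and the points $0,1$ type $3$. Write $i(c)$ for the type of $c$. Put $h_0=1$ and $h_1=n_{\mathcal S}$.

Let $\varepsilon$ be a formal parameter, and define
$$
\delta_c=h_c\,x_{\gamma_{i(c)}}\Bigl(\frac{\tau_c}{z-c}\Bigr)h_c^{-1}\in G\bigl(k(z)[[\varepsilon]]\bigr).
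$$
Here $\tau_c=\varepsilon$ for types $1$ and $2$. We choose $\tau_1=\pm1$ so that $\delta_1=x_{-\gamma}(-1/(z-1))$. The scalar $\tau_0\in1+\varepsilon^2k[[\varepsilon]]$ will be determined below.

Call an element *regular at* $c\in\mathbb P^1$ if it lies in $G(\mathcal O_{\mathbb P^1,c}[[\varepsilon]])$. Put $\Lambda=k[z,(z-c)^{-1}:c\in\Sigma]$ and
$$
g_0(z)=\begin{pmatrix}1/(z-1)&-1/z\\ z&0\end{pmatrix}.
$$
For $c$ of type $1$ or $2$, put $Z_c=\operatorname{Ad}(g_0(c)h_c)\,e_{\gamma_{i(c)}}$. It has colour $10$ or $01$ respectively, and has components only in degrees $-1,0,1$. Define $(y_1,y_2,y_3)\in Y$ by
$$
y_1=\sum_jZ_{a_j}(1),\qquad y_2=\sum_lZ_{b_l}(1),\qquad y_3=\sum_{j,l}\frac{[Z_{b_l},Z_{a_j}](1)}{a_j-b_l}.\tag{8}
$$

**Proposition 7.** *For every configuration, there are $\tau_0$ and $g\in G(\Lambda[[\varepsilon]])$ with the following properties.*

- **(a)** *For each $c\in\Sigma$, the element $g\delta_c^{-1}$ is regular at $c$.*
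- **(b)** *The element $\gamma^\vee(z)g$ is regular at $\infty$.*
- **(c)** *Its value at $\infty$ has the form $g_\infty=\Theta(q,y,h)$, for a $k[[\varepsilon]]$-point $(q,y,h)$ satisfying*
$$
y^{10}=\varepsilon y_1+O(\varepsilon^2),\qquad y^{01}=\varepsilon y_2+O(\varepsilon^2),\qquad y^{11}=\varepsilon^2y_3+O(\varepsilon^3).
$$

*Proof.* **Order zero.** Modulo $\varepsilon$,
$$
g_0\delta_0^{-1}=\begin{pmatrix}\frac1{z-1}&\frac{-1}{z-1}\\ z&-1\end{pmatrix},\qquad
g_0\delta_1^{-1}=\begin{pmatrix}\frac1z&\frac{-1}z\\ z&0\end{pmatrix},\qquad
\gamma^\vee(z)g_0=\begin{pmatrix}\frac z{z-1}&-1\\1&0\end{pmatrix}.
$$
These are regular at $0$, $1$ and $\infty$ respectively. The last has value $g_*$ at $\infty$.

**Order one.** Put $u_1=\sum Z_c/(z-c)$, summed over the points of types $1$ and $2$. Then $(1+\varepsilon u_1)g_0$ satisfies (a) and (b) modulo $\varepsilon^2$. For (b), note that conjugation by $\gamma^\vee(z)$ multiplies the degree $d$ component by $z^d$.

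**Higher orders.** Suppose that $g$ satisfies (a) and (b) modulo $\varepsilon^n$, with $n\ge2$. Since $G$ is smooth, we can lift $g$ modulo $\varepsilon^{n+1}$ and write
$$
g\delta_c^{-1}=(1+\varepsilon^n\xi_c)\cdot(\text{regular at }c),
$$
$$
\gamma^\vee(z)g=\bigl(1+\varepsilon^n\operatorname{Ad}(\gamma^\vee(z))\xi_\infty\bigr)\cdot(\text{regular at }\infty),
$$
with $\xi_c,\xi_\infty\in\mathfrak g\otimes k(z)$.

We want to replace $g$ by $(1-\varepsilon^n\xi)g$ with $\xi\in\mathfrak g\otimes\Lambda$. We need $\xi-\xi_c$ to be regular at each $c$, and $z^d(\xi-\xi_\infty)(d)$ to be regular at $\infty$ for each $d$. In degree $d$, the obstruction lies in $H^1(\mathbb P^1,\mathcal O(-d))\otimes\mathfrak g(d)$. This vanishes for $d\le1$. For $d=2$, the obstruction is
$$
\sum_{c\in\Sigma\cup\{\infty\}}\operatorname{Res}_c\xi_c(2)\,dz\ \in\ ke_\gamma.
$$
Modulo $\varepsilon$, the value of $g_0\delta_0^{-1}$ at $0$ fixes $e_\gamma$. So adding $t\varepsilon^n$ to $\tau_0$ changes the obstruction by $-te_\gamma$, and we can make it vanish. Induction proves (a) and (b).

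**The value at infinity.** Embed $G$ in some $GL(M)$, and grade $\operatorname{End}M$ by degree and colour. Write $g=ug_0$ with $u=1+\varepsilon u_1+\varepsilon^2u_2+\cdots$.

Let $c$ have type $1$ or $2$. Then
$$
u=(g\delta_c^{-1}g_0^{-1})\,(g_0\delta_cg_0^{-1}).
$$
The first factor is regular at $c$. In the second factor, the $\varepsilon$-term has the colour of $Z_c$ and polar part $Z_c/(z-c)$, while the $\varepsilon^2$-term has colour $00$. It follows that $u_2^{11}$ has at most a simple pole at $c$, with residue
$$
\sum_{c'}\frac{Z_{c'}Z_c}{c-c'}.
$$
Here $c'$ runs over the two points of the other type in $\{1,2\}$.

At $0$ and $1$, the function $u_2^{11}$ is regular, because $g_0,\delta_0,\delta_1$ have colour $00$. By (b), $u_2^{11}(1)$ vanishes at $\infty$. Its $z^{-1}$-coefficient there is the sum of its finite residues, which is $y_3$. Consequently
$$
g_\infty g_*^{-1}=1+\varepsilon(y_1+y_2)+\varepsilon^2v+O(\varepsilon^3),\qquad v^{11}(1)=y_3.
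$$

The $\varepsilon^2$-term of $\iota(\varepsilon y_1+\varepsilon y_2)$ has degree $2$. Therefore
$$
g_\infty\equiv\iota(\varepsilon y_1+\varepsilon y_2)\,(1+\varepsilon^2\xi)\,g_*\pmod{\varepsilon^3}
$$
for some $\xi\in\mathfrak g$ with $\xi^{11}(1)=y_3$.

By Lemma 6, write $\xi=\xi_Q+\xi_Y+\operatorname{Ad}(g_*)\xi_H$ with $\xi_Q\in\mathfrak q$, $\xi_Y\in Y$ and $\xi_H\in\operatorname{Lie}H$. The last summand has colour $00$, so $\xi_Y^{11}=y_3$. Modulo $\varepsilon^3$,
$$
g_\infty\equiv\Theta\bigl(1+\varepsilon^2\xi_Q,\ \ \varepsilon y_1+\varepsilon y_2+\varepsilon^2\xi_Y,\ \ 1+\varepsilon^2\xi_H\bigr).
$$
Since $\Theta$ is smooth at $(1,0,1)$, this factorization lifts to $k[[\varepsilon]]$. That proves (c). ∎

### 6.3. Dominance

**Proposition 8.** *The map from configurations to $Y$ defined by (8) is dominant, in every characteristic.*

*Proof.* Let $V_A$ be the standard representation of the $A$-th factor of $H$. By (4),
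$$
\mathfrak g^{10}=D_1\otimes V_1\otimes V_{12},\qquad
\mathfrak g^{01}=D_2\otimes V_2\otimes V_{12},\qquad
\mathfrak g^{11}=D_3\otimes V_1\otimes V_2.
$$
Each $D_i$ has dimension $8$ and a basis given by root vectors. Label the basis vectors by their pairings with $(\beta_3^\vee,\beta_{13}^\vee,\beta_{23}^\vee,\beta_{123}^\vee)$. The root $\gamma$ has label $({+}{+}{+}{+})$, and the degree of a label is half the sum of its entries.

| | All labels | Labels of degree $1$ |
|---|---|---|
| $D_1$ | $(0{\pm}0{\pm}),\ ({\pm}0{\pm}0)$ | $(0{+}0{+}),\ ({+}0{+}0)$ |
| $D_2$ | $(00{\pm}{\pm}),\ ({\pm}{\pm}00)$ | $(00{+}{+}),\ ({+}{+}00)$ |
| $D_3$ | $(0{\pm}{\pm}0),\ ({\pm}00{\pm})$ | $(0{+}{+}0),\ ({+}00{+})$ |

We identify $D_i(1)$ with $k^2$ using the last column. By equivariance, the bracket $\mathfrak g^{10}\times\mathfrak g^{01}\to\mathfrak g^{11}$ has the form
$$
[f\otimes u\otimes v,\ f'\otimes u'\otimes v']=\det(v,v')\,(f\cdot f')\otimes u\otimes u'.
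$$
The product of two basis vectors is $\pm$ a basis vector if their labels add up to a label of $D_3$. Otherwise it is zero.

**Coordinates.** Let $c$ have type $1$ or $2$. As $h_c$ varies,
$$
\operatorname{Ad}(h_c)e_{\gamma_{i(c)}}=f\otimes u_c\otimes v_c
$$
runs over all nonzero pure tensors in $\bigotimes_{A\ni i(c)}V_A$. The vector $f$ has coordinates $f_{\pm\pm}$ at the labels $(0{\pm}0{\pm})$ for type $1$, and at $(00{\pm}{\pm})$ for type $2$. The only relation among them is $f_{+-}f_{-+}=\pm f_{++}f_{--}$.

The element $g_0(c)$ fixes the root vectors of degree $0$. Those of degree $\pm1$ form copies of the standard representation of the $SL_2$ attached to $\gamma$. Thus $Z_c(0)$ has the unchanged coordinates $f_{+-},f_{-+}$, and
$$
Z_c(1)=(t_c,t_c')\otimes u_c\otimes v_c,\qquad t_c=\frac{f_{++}}{c-1},\qquad t'_c=\pm\frac{f_{--}}c.
$$

For $a$ of type $1$ and $b$ of type $2$, the only contributions to $[Z_b,Z_a](1)$ come from
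$$
(0{+}0{-})+(00{+}{+})=(0{+}0{+})+(00{+}{-})=(0{+}{+}0),
$$
$$
(0{-}0{+})+({+}{+}00)=({+}0{+}0)+(00{-}{+})=({+}00{+}).
$$
Put $r_c=\pm f_{+-}/t_c$ and $r'_c=\pm f_{-+}/t'_c$. With suitable signs, depending only on the type of $c$, we obtain
$$
y_3=\sum_{a,b}\det(v_a,v_b)\left(t_at_b\,\frac{r_a-r_b}{a-b},\ \ t'_at'_b\,\frac{r'_a-r'_b}{a-b}\right)\otimes u_a\otimes u_b,\tag{9}
$$
where $a\in\{a_1,a_2\}$ and $b\in\{b_1,b_2\}$.

The relation among the $f_{\pm\pm}$ says that $P_c=(c,r_c,r'_c)$ lies on the smooth irreducible quadric
$$
S_i:\quad rr'=\sigma_i\,z(z-1),
$$
where $i=i(c)$ and $\sigma_i=\pm1$. The values of these signs will not matter. The data $(t_c,t_c',u_c,v_c)$ and $P_c\in S_{i(c)}$ can be prescribed generically and independently.

**The first two components.** Each of $y_1,y_2$ is a sum of two general pure tensors in $k^2\otimes k^2\otimes k^2$. Such sums are dense, because the tangent spaces to the pure tensors at $e_1^{\otimes3}$ and $e_2^{\otimes3}$ span the whole space. Neither $y_1$ nor $y_2$ depends on the points $P_c$.

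**The third component.** Fix general $(t_c,t'_c,u_c,v_c)$. By (9), $y_3$ is an invertible linear function of the eight slopes of the four lines $P_aP_b$. It therefore suffices to show that the slope map
$$
S_1^2\times S_2^2\dashrightarrow k^8
$$
is dominant. Both sides have dimension $8$. We show that its differential is injective at
$$
P_{a_1}=(0,1,0),\quad P_{a_2}=(0,0,1),\quad P_{b_1}=(1,1,0),\quad P_{b_2}=(1,0,0),
$$
where the slope map is defined.

A tangent vector in the kernel satisfies
$$
\dot P_a-\dot P_b=\lambda_{ab}(P_a-P_b)
$$
for scalars $\lambda_{ab}$. The four points are not coplanar, so the only linear relation among the four vectors $P_a-P_b$ is their alternating sum. Hence all $\lambda_{ab}$ equal one scalar $\lambda$. It follows that
$$
\dot P_c=\lambda P_c+(d_0,d_1,d_2)
$$
for a single vector $(d_0,d_1,d_2)$. Tangency to the quadrics at the four points gives
$$
d_2=-\sigma_1d_0,\qquad d_1=-\sigma_1d_0,\qquad d_2=\sigma_2(\lambda+d_0),\qquad 0=\sigma_2(\lambda+d_0).
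$$
So $d_0=d_1=d_2=\lambda=0$, in every characteristic. ∎

## 7. Proof of Theorem B

Let $V$ be the finite-dimensional $G$-module generated by $w$. Let $n$ be the largest degree occurring in $V$, and let $\pi:V\to V(n)$ be the projection. The root $\gamma$ is conjugate to the highest root, which has height $17$. So (S3) gives
$$
n\ge34m.\tag{10}
$$

**Step 1: choosing a configuration.** The kernel of $\pi$ is $Q$-stable, and $W$ is $H$-stable. Consider the polynomial map
$$
f:Y\to\operatorname{Hom}(W,V(n)),\qquad f(y)=\pi\circ\iota(y)g_*|_W.
$$
It is nonzero. Otherwise Lemma 6 would give $\pi(gW)=0$ for all $g\in G$, although $W$ generates $V$.

Give the three summands of $Y$ the weights $1,1,2$. Let $f_0$ be the lowest nonzero weighted homogeneous part of $f$. By Proposition 8, a general configuration satisfies $f_0(y_1,y_2,y_3)\ne0$.

For $A\in\{12,13,23\}$, put $\Sigma_A=\{c\in\Sigma:\ i(c)\in A\}$. This set has four elements. For $c\in\Sigma_A$, let $p_{c,A}\in\mathbb P^1$ be the image of $[1:0]$ under the $A$-component of $h_c$.

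For $c=0,1$ these points are $[1:0]$ and $[0:1]$. All the others vary freely with the configuration. Hence a general configuration also satisfies the hypotheses of Lemma 5 on the points $p_{c,A}$. Fix a configuration with both properties.

Take $g$ as in Proposition 7. By part (c), the leading $\varepsilon$-coefficient of $f(y)$ is $f_0(y_1,y_2,y_3)\ne0$. Therefore
$$
\pi(g_\infty W)\ne0.\tag{11}
$$

**Step 2: a nonzero polynomial.** Define
$$
\Psi(z,x)=\prod_{c\in\Sigma}(z-c)^{6m}\cdot\pi\bigl(g(z)\,w(x)\bigr).
$$
This is a power series in $\varepsilon$ with coefficients in $V(n)\otimes\Lambda[x]$. It is homogeneous of degree $2m$ in each $x_A$.

For $c\in\Sigma$, we have
$$
g\,w(x)=(g\delta_c^{-1})\,h_c\,x_{\gamma_{i(c)}}\Bigl(\frac{\tau_c}{z-c}\Bigr)\,w(h_c^{-1}x).
$$
By Proposition 7(a) and (7), every $\varepsilon$-coefficient of $\Psi$ is regular at $z=c$, with coordinates in the ideal
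$$
\prod_{A\ni i(c)}(z-c,\ \ell_{c,A})^m,\qquad \ell_{c,A}=(h_c^{-1}x)_{A,2}.\tag{12}
$$
In particular, these coefficients are polynomials in $z$.

By Proposition 7(b),
$$
z^n\,\pi(g\,w(x))=\pi\bigl(\gamma^\vee(z)\,g\,w(x)\bigr)
$$
is regular at $\infty$, with value $\pi(g_\infty w(x))$. The vectors $w(x)$ span $W$, so (11) shows that $\Psi\ne0$. By (10),
$$
\deg_z\Psi\le36m-n\le2m.
$$

**Step 3: the contradiction.** Choose a nonzero coordinate of a nonzero $\varepsilon$-coefficient of $\Psi$. Specialize $x_1,x_2,x_3,x_{123}$ to general values. The result is a nonzero section of $\mathcal O(2m,2m,2m,2m)$ in the variables $z,x_{12},x_{13},x_{23}$. By (12), it satisfies the vanishing conditions of Lemma 5, which says that it is zero.

Hence no vector satisfying (S1)–(S3) exists. By Proposition 3, Theorem B follows. ∎
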